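\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\diag}{diag}

\title{Mass-Producing Every Linear Map at Quasi-Linear Cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Applying a typical $n\times n$ matrix to one vector takes about $n^2$ operations. Applying it to many vectors is cheaper, and fast rectangular matrix multiplication brings the cost per vector down to $n^{1+o(1)}$. The known proofs, including those based on the recent bound $\omega\le 9/4$, do not give a polylogarithmic bound on the factor $n^{o(1)}$.

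We show that the cost per vector is quasi-linear. Over every field, an $n\times n$ matrix and an $n\times M$ matrix can be multiplied with $O(nM\log^6 n)$ operations as soon as $M\ge n^{C\log n}$, for an absolute constant $C$. This is within a polylogarithmic factor of the size of the input, and all additions and multiplications by constants are counted. As $M\to\infty$, the cost per vector improves to $n(\log n)^{3+o(1)}$. We also give a tradeoff that is uniform over all $M\ge n^2$.

It follows that linear operations are almost free in mass production: a function with $n$ inputs, outputs and non-scalar multiplications in total can be evaluated on quasipolynomially many inputs at cost $n\polylog n$ each. It also follows that no lower bound method for linear circuits that is additive under direct sums can prove a bound above $n(\log n)^{3+o(1)}$.

The algorithm is explicit and does not use the laser method, border rank or the asymptotic spectrum. It packs many matrix products into one multivariate convolution with only a second-order loss of space, and then makes them agree by means of a locally decodable code.
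\end{abstract}

\section{Introduction}

Since Strassen's algorithm~\cite{Str69}, progress on matrix multiplication has mostly been measured by exponents. Write $T(n,m,d)$ for the number of arithmetic operations needed to multiply an $n\times m$ matrix by an $m\times d$ matrix, and $\omega(a,b,c)$ for the exponent of $T(n^a,n^b,n^c)$. A bound on an exponent hides a factor $n^{o(1)}$, and for the best algorithms this factor is large.

Alman and Yu~\cite{AY25} studied this hidden factor. A rank bound $t$ for $n\times n$ matrix multiplication gives a recursive algorithm whose leading constant is about $n^2$, and they reduced the constant to $2^{O((\log n)^{2/3+\varepsilon})}$. They observed that the recursion spends its time applying one fixed matrix to a very large number of vectors, and their main technical step is an algorithm for such \emph{very rectangular} products. They also emphasized the question of when the overhead of matrix multiplication can be made polylogarithmic, which is what many applications in fine-grained complexity require.

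The basic problem behind their work is the following one.
\begin{center}
\emph{What does it cost, per vector, to apply an arbitrary $n\times n$ matrix to many vectors?}
\end{center}
This is the linear case of the \emph{mass production} problem, which Uhlig~\cite{Uhl74} studied for Boolean functions. For a single vector, counting arguments show that most matrices need $\Omega(n^2/\log n)$ operations. For any number of vectors, the cost per vector is $\Omega(n)$.

Lotti and Romani~\cite{LR83} proved that $\omega(1,1,K)-(K+1)\to0$ as $K\to\infty$, so the answer is $n^{1+o(1)}$. For four decades the best rate of convergence was $O(1/\log K)$; see \cite{HP98} and the account in \cite{ALP26}. After OpenAI's proof that $\omega\le9/4$~\cite{OAI26}, Uzna\'nski~\cite{Uzn26} obtained
\begin{equation}\label{eq:uz}
\omega(1,1,K)\le K+1+\frac1{4K}\qquad(K\ge 1/2),
\end{equation}
and Amanov, van den Berg and Zuiddam~\cite{ABZ26} extended this to all fields. These are statements about a fixed $K$. They are proved through Strassen's duality theorem, and they give no bound on the hidden factor or on its dependence on $K$.

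Polylogarithmic overhead is known for shapes in which one of the three matrices is polynomially larger than the other two. The classical example is Coppersmith's algorithm~\cite{Cop82} for $N\times N^{0.17}$ by $N^{0.17}\times N$ products (see \cite{Wil14} for the operation count). The rectangular algorithm of \cite[Theorem~6.2]{AY25} is also designed for an unbalanced shape. Mass production of a square matrix has no such slack, because the input and the output have the same size, and padding it to an unbalanced shape costs a polynomial factor. To our knowledge, no bound of the form $n\polylog n$ per vector was known, however many vectors are given.

\section{Our Results}

All results hold over every field, with absolute implied constants. Logarithms are in base $2$.

\subsection{Polylogarithmic Overhead}

Our main theorem determines the cost of very rectangular matrix multiplication up to a polylogarithmic factor.

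\begin{theorem}\label{thm:main}
There is a constant $C$ such that, for all $n\ge2$ and all $M\ge n^{C\log n}$,
\[
T(n,n,M)=O(nM\log^6 n).
\]
\end{theorem}

The entries of both matrices are inputs here, so the $n\times n$ matrix is not preprocessed for free. The overhead depends only on $n$, which may be much smaller than $M$. For fewer vectors we have the following tradeoff, in which $K$ may be any function of $n$.

\begin{theorem}\label{thm:tradeoff}
There is a constant $C'$ such that, for all $n\ge2$, all $K\ge2$ and all $M\ge n^K$,
\[
T(n,n,M)=O\big(nM\cdot n^{C'(\log K)/K}\cdot\log^6 n\big).
\]
\end{theorem}

We do not improve $\omega$ or any fixed rectangular exponent. For large constant $K$, \eqref{eq:uz} is stronger than Theorem~\ref{thm:tradeoff}. Our contribution is the regime of growing $K$, in which the polynomial overhead disappears altogether.

The number of vectors in Theorem~\ref{thm:main} cannot be reduced much without improving \eqref{eq:uz}. Suppose that $T(n,n,n^K)\le n^{K+1}\log^c n$ for a sufficiently large $n$ and an integer $1\le K\le \log n/(5c\log\log n)$. Tensor rank is at most twice the number of operations, so $\omega(1,1,K)\le K+1+(1+c\log\log n)/\log n<K+1+1/(4K)$. Thus our threshold $K=O(\log n)$ is within a factor $O(\log\log n)$ of what the current exponents allow.

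\subsection{The Amortized Complexity of a Linear Map}

With more vectors, the power of the logarithm drops.

\begin{theorem}\label{thm:limit}
For all $n\ge4$ and all $M$ that are sufficiently large in terms of $n$,
\[
T(n,n,M)=O\big(nM\log^3 n\,(\log\log n)^5\big).
\]
\end{theorem}

Let $\size(A)$ be the size of the smallest circuit for $v\mapsto Av$. Theorem~\ref{thm:limit} says that the amortized size $\inf_M\size(A\otimes I_M)/M$ of every $n\times n$ matrix is at most $n(\log n)^{3+o(1)}$. This limits an entire class of lower bound arguments.

\begin{corollary}\label{cor:barrier}
Let $\mu$ be a function on matrices with $\mu(A)\le\size(A)$ and $\mu(A\oplus B)\ge\mu(A)+\mu(B)$ for all $A,B$. Then $\mu(A)\le n(\log n)^{3+o(1)}$ for every $n\times n$ matrix $A$.
\end{corollary}

\subsection{Linear Operations Are Almost Free}

Tensor rank and multiplicative complexity count only the products of two non-constant quantities. The gap between this count and the true number of operations is the source of the leading constants in \cite{AY25}. We show that in mass production the gap is at most polylogarithmic, for every computation.

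\begin{theorem}\label{thm:free}
Suppose that $f$ is computed by a circuit of any size in which the numbers of inputs, outputs and non-scalar multiplications sum to $n\ge2$. If $M\ge n^{C\log n}$, then $f$ can be evaluated on $M$ independent inputs with $O(nM\log^7 n)$ operations in total.
\end{theorem}

Over $\F_2$, this says that the amortized Boolean circuit size of a function is at most its number of inputs, outputs and AND gates, times a polylogarithmic factor. The XOR gates need not be counted. In Section~\ref{sec:apps} we also obtain quasi-linear circuits for Kronecker products of large matrices, and polylogarithmic leading constants for recursive bilinear algorithms.

\section{Technique Overview}

\subsection{A Convolution with Almost No Waste}

Let $P=2b+1$, and consider polynomials in $t$ represented by their values at $P$ points. Multiplication by a linear polynomial is then a diagonal map. In suitable bases it is block triangular. One diagonal block multiplies polynomials of degree less than $b$, and has shape $(b+1)\times b$. The other diagonal block is its transpose, of shape $b\times(b+1)$. We think of the first block as \emph{expanding} and the second as \emph{contracting}.

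An expanding block lets us increase the number of rows of the matrix being applied by a factor $1+1/b$, and a contracting block does the same for the columns. The price is the space that we fail to use. The geometric mean of the two dimensions of a block is $\sqrt{b(b+1)}$, which is less than $P/2$ by a factor of only $1+O(1/b^2)$. So the gain is of first order in $1/b$, while the loss is of second order.

We use $N=O(b\log n)$ variables. This is enough for the gains to accumulate to an $n\times n$ matrix, and the losses accumulate only to $n^{1/(4b)}$. For $b$ near $\log n$, the loss is negligible and the transforms cost $N^{1+o(1)}=\polylog n$ operations per entry.

The idea of cutting a long convolution into polynomial products and their transposes comes from OpenAI's proof that $\omega\le9/4$~\cite[Lemma~4.2]{OAI26}, and our growth step is a relative of their Lemma~4.1. Their argument uses degenerations of convolutions of large degree, at many scales. We use polynomials of degree one in each variable, and we use each variable once. This lets us remove all off-diagonal blocks exactly, at a total cost of a factor $O(\sqrt N)$.

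\subsection{Making the Blocks Agree}

With $N$ variables there is one diagonal block for each subset $\pi\subseteq[N]$, the set of variables in which it contracts. Each block with $|\pi|=N/2$ can apply the desired matrix $A$. However, different blocks need different convolution kernels $K_\pi$ to do so, and a single convolution has only one kernel.

This is the obstacle that \cite{OAI26} overcomes by a separation lemma, which Li~\cite{Li26} calls \emph{untwisting}. That lemma is a degeneration. We replace it by an exact construction with a small, explicit cost. We run many convolutions, whose kernels form a codeword of a locally decodable code for the message $(K_\pi)_\pi$. Each vector is sent to block $\pi$ in a few of the convolutions, and a linear combination of the answers gives the effect of $K_\pi$. Requests for different $\pi$ occupy different blocks, so they never compete.

The use of coding to serve many requests at once goes back to Uhlig~\cite{Uhl74} and to batch codes~\cite{IKOS04}. We use two codes. The Hadamard code needs two queries and gives Theorem~\ref{thm:limit}. A matching vector code built from points on a sphere, as in \cite{Beh46,DGY11}, is short enough to give Theorems~\ref{thm:main} and~\ref{thm:tradeoff}.

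\section{Preliminaries}

We work with circuits over a field $\F$ whose gates are $+$, $-$ and $\times$. Arbitrary constants are allowed, and multiplication by a constant counts as an operation. We write $\otimes$ for the Kronecker product and $[N]=\{1,\dots,N\}$.

We use three standard facts.
\begin{enumerate}
\item \emph{Transposition.} For an $m\times n$ matrix $A$, we have $\size(A^\top)=O(\size(A)+m+n)$ \cite[Chapter~13]{BCS97}.
\item \emph{Kronecker powers.} For a $P\times P$ matrix $U$, we have $\size(U^{\otimes N})\le NP^{N-1}\size(U)$, by applying one factor at a time.
\item \emph{Evaluation and interpolation.} For polynomials of degree less than $P$, evaluation and interpolation at $P$ fixed distinct points take $O(P\log^3P)$ operations over any field \cite[Chapters~8 and~10]{GG13}.
\end{enumerate}
By splitting the vectors into groups, we also have
\begin{equation}\label{eq:block}
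T(n,n,M)\le \frac{2M}{M_0}\,T(n,n,M_0)\qquad\text{for all }M\ge M_0.
\end{equation}

Our construction needs a field that is not too small.

\begin{lemma}\label{lem:field}
Let $Q\ge2$. Every field $\F$ has an extension $\mathbb E$ containing a nonzero element $\gamma$ whose powers $1,\gamma,\dots,\gamma^{Q-1}$ are distinct, such that a matrix multiplication circuit over $\mathbb E$ can be simulated over $\F$ with $O(\log^2Q)$ times as many operations.
\end{lemma}

\begin{proof}
If $\F$ is infinite, take $\mathbb E=\F$, since only finitely many elements are roots of unity of order less than $Q$. Otherwise let $\mathbb E$ have degree $e=\lceil\log(Q+1)\rceil$ over $\F$, and let $\gamma$ generate its multiplicative group. In a power basis, an operation in $\mathbb E$ takes $O(e^2)$ operations in $\F$. The outputs are the coordinates of the basis element $1$.
\end{proof}

\section{Many Matrix Products from One Convolution}\label{sec:core}

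Throughout this section and the next, fix integers $b\ge2$ and $n>2b$, and put
\[
P=2b+1,\qquad r=2b,\qquad L=b\log n .
\]
In this section we assume that $\F$ has at least $P$ elements. For $\epsilon\in\{0,1\}$, let $X_\epsilon$ be the $(b+1)\times b$ matrix of multiplication by $t^\epsilon$, from polynomials of degree less than $b$ to polynomials of degree at most $b$, in the monomial bases.

\subsection{Splitting a Diagonal Map}

Choose distinct $a_1,\dots,a_P\in\F$, and let $\Delta=\diag(a_1,\dots,a_P)$.

\begin{lemma}\label{lem:split}
There are $P\times P$ matrices $U,V$, with $\size(U),\size(V)=O(P\log^3P)$, such that for both $\epsilon\in\{0,1\}$,
\[
U\Delta^\epsilon V=\begin{pmatrix}X_\epsilon&*\\0&X_\epsilon^\top\end{pmatrix}.
\]
Here the rows are split as $(b+1)+b$ and the columns as $b+(b+1)$.
\end{lemma}

\begin{proof}
Let $E_j$ be the $P\times j$ matrix that evaluates a polynomial of degree less than $j$ at $a_1,\dots,a_P$. Then $\Delta^\epsilon E_b=E_{b+1}X_\epsilon$. Let $J$ be the left inverse of $E_{b+1}$ that interpolates from the first $b+1$ points. Thus $J\Delta^\epsilon E_b=X_\epsilon$.

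Let $W$ be the diagonal matrix with entries $w_i=\prod_{j\ne i}(a_i-a_j)^{-1}$. The sum $\sum_iw_ia_i^e$ is the coefficient of $t^{P-1}$ in the Lagrange interpolant of $t^e$, so it vanishes for $0\le e\le P-2=2b-1$. Hence $E_b^\top WE_{b+1}=0$. Define
\[
U=\begin{pmatrix}J\\E_b^\top W\end{pmatrix},\qquad V=\begin{pmatrix}E_b&W^{-1}J^\top\end{pmatrix}.
\]
The upper left block of $U\Delta^\epsilon V$ is $X_\epsilon$. The lower left block is $E_b^\top WE_{b+1}X_\epsilon=0$. Since $W$ and $\Delta$ are diagonal, the lower right block is $E_b^\top\Delta^\epsilon J^\top=X_\epsilon^\top$. The size bounds follow from fast evaluation and interpolation, together with transposition.
\end{proof}

\subsection{Growing the Matrix}

The next lemma trades one extra degree for longer vectors.

\begin{lemma}\label{lem:grow1}
Let $k\ge b$ and $k'=k+\lfloor k/b\rfloor$. There is a $k\times k'$ matrix $G_k(t)$, with entries of degree at most one, with the following property. The map $v\mapsto G_k(t)v$, from vectors of $k'$ polynomials of degree less than $b$ to vectors of $k$ polynomials of degree at most $b$, has a linear left inverse computable with at most $k'b$ operations.
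\end{lemma}

\begin{proof}
First let $k=b$. Map $(v_0,\dots,v_b)$ to $(u_1,\dots,u_b)$, where $u_i=v_i-tv_{i-1}$. Write $v_{i,e}$ and $u_{i,e}$ for the coefficients of $t^e$. Then $u_{i,e}=v_{i,e}-v_{i-1,e-1}$, where $v_{i,-1}=v_{i,b}=0$. For $0\le i\le b$ and $0\le e<b$, we recover
\[
v_{i,e}=v_{i-1,e-1}+u_{i,e}\quad\text{if }e<i,\qquad\qquad v_{i,e}=v_{i+1,e+1}-u_{i+1,e+1}\quad\text{if }e\ge i.
\]
The first recurrence stays in the region $e<i$ and ends at $e=-1$. The second stays in the region $e\ge i$ and ends at $e=b$. Each coefficient takes one operation.

For general $k$, take the direct sum of $\lfloor k/b\rfloor$ copies of this matrix and an identity matrix of order $k\bmod b$.
\end{proof}

We iterate the lemma with a new variable at each step. Let $n_0=r$ and $n_{s+1}=n_s+\lfloor n_s/b\rfloor$. Let $h\ge1$ be the least index with $n_h\ge n$, and define the $r\times n_h$ matrix
\[
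G(t_1,\dots,t_h)=G_{n_0}(t_1)\,G_{n_1}(t_2)\cdots G_{n_{h-1}}(t_h)=\sum_{\epsilon\in\{0,1\}^h}G^{(\epsilon)}t^\epsilon .
\]
Since $n_{s+1}-b\ge(1+1/b)(n_s-b)$ and $n_{s+1}\le(1+1/b)n_s$, we have
\begin{equation}\label{eq:ns}
b(1+1/b)^s\le n_s\le r(1+1/b)^s .
\end{equation}
For $\epsilon\in\{0,1\}^h$, write $X_\epsilon=X_{\epsilon_1}\otimes\dots\otimes X_{\epsilon_h}$. Multiplication by $G$, on vectors of polynomials of degree less than $b$ in each variable, has the matrix
\[
\Gamma=\sum_{\epsilon\in\{0,1\}^h}G^{(\epsilon)}\otimes X_\epsilon\ :\ \F^{n_h}\otimes\F^{b^h}\longrightarrow\F^{r}\otimes\F^{(b+1)^h}.
\]

\begin{lemma}\label{lem:grow}
The matrix $\Gamma$ has a left inverse $\Lambda$ with $\size(\Lambda),\size(\Lambda^\top)=O(hr(b+1)^h)$.
\end{lemma}

\begin{proof}
Given $v$, put $v^{(h)}=v$ and $v^{(s-1)}=G_{n_{s-1}}(t_s)v^{(s)}$, so that $v^{(0)}=Gv$. The vector $v^{(s)}$ has degree less than $b$ in $t_1,\dots,t_s$, and degree at most $b$ in the other variables. We recover $v^{(s)}$ from $v^{(s-1)}$ by applying Lemma~\ref{lem:grow1} in the variable $t_s$, once for each monomial in the other variables. By \eqref{eq:ns}, this takes at most $n_sb^s(b+1)^{h-s}\le r(b+1)^h$ operations. Now sum over $s$, and use transposition for $\Lambda^\top$.
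\end{proof}

\subsection{Packing the Products}

Put
\[
N=2h,\qquad \Pi=\{\pi\subseteq[N]:|\pi|=h\},\qquad m=n_hb^N .
\]
Our convolution will act on a space of dimension $rP^N$, and it will process $|\Pi|$ vectors of length $m$. The following lemma shows that little of the space is wasted.

\begin{lemma}\label{lem:count}
We have $n\le n_h\le2n$ and $h\le(b+1)\ln n=O(L)$. Moreover,
\[
|\Pi|\,m\ \le\ rP^N\ \le\ 4\sqrt h\cdot n^{1/(4b)}\cdot|\Pi|\,m .
\]
\end{lemma}

\begin{proof}
We have $n_h\le2n_{h-1}<2n$. By \eqref{eq:ns}, $b(1+1/b)^{h-1}<n$. Since $\ln(1+1/b)\ge1/(b+1)$, this gives $h<1+(b+1)(\ln n-\ln b)\le(b+1)\ln n$.

Put $y=4b(b+1)=P^2-1$. Using \eqref{eq:ns} and $4^h/(2\sqrt h)\le|\Pi|\le4^h$, we get
\[
\frac{b}{2\sqrt h}\,y^h\le|\Pi|\,m\le r\,y^h .
\]
Finally, $y^h\le P^N=y^h(1+1/y)^h\le y^h\exp(h/y)\le y^hn^{1/(4b)}$.
\end{proof}

Let $\K$ be the space of $r\times r$ matrices whose entries are multilinear polynomials in $t_1,\dots,t_N$. We call its elements \emph{kernels}, and represent them by their $r^22^N$ coefficients. For $\pi\in\Pi$, let $t_\pi$ and $t_{\bar\pi}$ list the variables inside and outside $\pi$, in increasing order. For an $n_h\times n_h$ matrix $A$, define the kernel
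\[
K_\pi(A)=G(t_{\bar\pi})\,A\,G(t_\pi)^\top .
\]

\begin{proposition}\label{prop:core}
There are linear maps $B_\pi:\K\to\F^{m\times m}$, for $\pi\in\Pi$, with the following properties.
\begin{enumerate}
\item[(a)] For every $A$ and every $\pi$, we have $B_\pi(K_\pi(A))=A\otimes I_{b^N}$.
\item[(b)] Given one kernel $K$ and vectors $v_\pi\in\F^m$ for $\pi\in\Pi$, all the vectors $B_\pi(K)v_\pi$ can be computed with $O(rP^NL\log^3L)$ operations in total.
\item[(c)] Given $A$, all the kernels $K_\pi(A)$ can be computed with $O(r^2P^N)$ operations.
\end{enumerate}
\end{proposition}

\begin{proof}
For $K=\sum_{\epsilon\in\{0,1\}^N}K^{(\epsilon)}t^\epsilon$, define
\[
\C(K)=\sum_{\epsilon}K^{(\epsilon)}\otimes\bigotimes_{s=1}^N(U\Delta^{\epsilon_s}V)
=(I_r\otimes U^{\otimes N})\Big(\sum_\epsilon K^{(\epsilon)}\otimes\bigotimes_{s=1}^N\Delta^{\epsilon_s}\Big)(I_r\otimes V^{\otimes N}).
\]
Up to reordering coordinates, the middle factor is block diagonal. Its blocks are the $r\times r$ matrices $K(a)$ for $a\in\{a_1,\dots,a_P\}^N$.

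Split the rows and columns in each of the $N$ factors as in Lemma~\ref{lem:split}. This partitions $\C(K)$ into blocks $\C(K)_{\rho,\pi}$ indexed by subsets $\rho,\pi\subseteq[N]$, which record the factors in which the second group of rows or columns is taken. The lower left block in Lemma~\ref{lem:split} is zero, so $\C(K)_{\rho,\pi}=0$ unless $\rho\subseteq\pi$. All sets in $\Pi$ have the same size. Therefore, for every kernel $K$,
\begin{equation}\label{eq:orth}
\C(K)_{\rho,\pi}=0\qquad\text{for distinct }\rho,\pi\in\Pi .
\end{equation}

Fix $\pi\in\Pi$, and order the factors so that $\F^r$ comes first, followed by those outside $\pi$ and then those inside $\pi$. Writing $\epsilon'$ and $\epsilon''$ for the parts of $\epsilon$ outside and inside $\pi$, we have
\[
\C(K)_{\pi,\pi}=\sum_{\epsilon',\epsilon''\in\{0,1\}^h}K^{(\epsilon',\epsilon'')}\otimes X_{\epsilon'}\otimes X_{\epsilon''}^\top .
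\]
On $\F^m=\F^{n_h}\otimes\F^{b^h}\otimes\F^{b^h}$, let $\Gamma_{12}$ denote $\Gamma$ acting on the first two factors, and let $\Gamma_{13}$ denote $\Gamma$ acting on the first and third. Let $\Lambda_{12}$ and $\Lambda_{13}$ be the corresponding left inverses from Lemma~\ref{lem:grow}. We define
\[
B_\pi(K)=\Lambda_{12}\ \C(K)_{\pi,\pi}\ \Lambda_{13}^\top .
\]

(a) The coefficients of $K_\pi(A)$ are $G^{(\epsilon')}A\,(G^{(\epsilon'')})^\top$. By the mixed product property,
\[
\C(K_\pi(A))_{\pi,\pi}=\Gamma_{12}\,(A\otimes I_{b^h}\otimes I_{b^h})\,\Gamma_{13}^\top .
\]
The claim follows from $\Lambda_{12}\Gamma_{12}=I$ and $\Gamma_{13}^\top\Lambda_{13}^\top=I$.

(b) Form the vector that has $\Lambda_{13}^\top v_\pi$ in column block $\pi$ for each $\pi\in\Pi$, and zero in all other blocks. Apply $\C(K)$ to it, and then apply $\Lambda_{12}$ to row block $\pi$ for each $\pi\in\Pi$. By \eqref{eq:orth}, the results are the vectors $B_\pi(K)v_\pi$.

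By Lemma~\ref{lem:grow}, all uses of $\Lambda$ and $\Lambda^\top$ cost $O(4^h\cdot b^h\cdot hr(b+1)^h)=O(hrP^N)$. The maps $I_r\otimes U^{\otimes N}$ and $I_r\otimes V^{\otimes N}$ cost $O(NrP^N\log^3P)$. We compute the matrices $K(a)$ by substituting one variable at a time, at cost $O(r^2\sum_{s=1}^NP^s2^{N-s})=O(r^2P^N)$. Applying them costs another $O(r^2P^N)$. Since $N$, $r$ and $P$ are all $O(L)$, the total is as claimed.

(c) The kernels $K_\pi(A)$ differ only in the names of their variables, so it suffices to compute one of them. It has $r^22^N$ coefficients, each a linear form in $n_h^2$ inputs. By \eqref{eq:ns} we have $n_h^2\le4b^2(3/2)^N$, and so $n_h^22^N\le4b^23^N\le9P^N$. The last inequality holds because $(P/3)^N\ge(P/3)^2\ge4b^2/9$.
\end{proof}

\section{Untwisting with a Locally Decodable Code}\label{sec:untwist}

Proposition~\ref{prop:core} would finish the proof if a single kernel worked for every $\pi$. In this section we get around the dependence on $\pi$.

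\subsection{Schedules}

\begin{definition}
A \emph{$q$-query schedule} consists of a nonempty finite set $\Xi$, scalars $\lambda_{\xi,\rho}\in\F$ for $\xi\in\Xi$ and $\rho\in\Pi$, and, for each $\pi\in\Pi$, a family $\mathcal R_\pi$ of $\lceil|\Xi|/(2q)\rceil$ pairwise disjoint subsets of $\Xi$. For each $\pi\in\Pi$ and each $R\in\mathcal R_\pi$, there must be scalars $(\nu_\xi)_{\xi\in R}$ with
\begin{equation}\label{eq:decode}
\sum_{\xi\in R}\nu_\xi\lambda_{\xi,\rho}=\begin{cases}1&\text{if }\rho=\pi,\\0&\text{if }\rho\in\Pi\setminus\{\pi\}.\end{cases}
\end{equation}
\end{definition}

No disjointness is required between the families for different $\pi$.

\begin{lemma}\label{lem:untwist}
If $|\F|\ge P$ and there is a $q$-query schedule on a set $\Xi$, then there is an integer $1\le M_0\le(2b)^N|\Xi|$ with
\[
T(n,n,M_0)=O\big(M_0\cdot n^{1+1/(4b)}\cdot qL^{3/2}\log^3L\big).
\]
\end{lemma}

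\begin{proof}
Put $z=\lceil|\Xi|/(2q)\rceil$ and $M_0=z\,|\Pi|\,b^N$. Pad the input matrix $A$ and the $M_0$ input vectors with zeros to dimension $n_h$. Divide the vectors into groups of $b^N$, with one group for each pair $(\pi,R)$ such that $\pi\in\Pi$ and $R\in\mathcal R_\pi$. Regard each group as a vector $v_{\pi,R}\in\F^m$. We must compute all the vectors $(A\otimes I_{b^N})v_{\pi,R}$.

First compute the kernels $K_\rho(A)$ for $\rho\in\Pi$. Then, for each $\xi\in\Xi$, compute
\[
K_\xi=\sum_{\rho\in\Pi}\lambda_{\xi,\rho}K_\rho(A)
\]
and run the circuit of Proposition~\ref{prop:core}(b) on the kernel $K_\xi$. Its input $v_\pi$ is $v_{\pi,R}$ if $\xi\in R\in\mathcal R_\pi$, and it is zero if no set in $\mathcal R_\pi$ contains $\xi$. This is well defined because the sets in $\mathcal R_\pi$ are disjoint. Finally, for each pair $(\pi,R)$, output
\[
\sum_{\xi\in R}\nu_\xi\,B_\pi(K_\xi)\,v_{\pi,R}=B_\pi(K_\pi(A))\,v_{\pi,R}=(A\otimes I_{b^N})\,v_{\pi,R}.
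\]
The first equality uses \eqref{eq:decode} and the linearity of $B_\pi$. The second is Proposition~\ref{prop:core}(a).

For each $\xi$, computing $K_\xi$ takes at most $2|\Pi|r^22^N\le2r^24^N\le2r^2P^N$ operations. Adding the contributions of $\xi$ to the outputs takes at most $2|\Pi|m\le2rP^N$ operations. Together with Proposition~\ref{prop:core}(b) and (c), the total cost is $O(|\Xi|\,rP^NL\log^3L)$. By Lemma~\ref{lem:count},
\[
|\Xi|\,rP^N\le2qz\cdot4\sqrt h\,n^{1/(4b)}\,|\Pi|\,n_hb^N\le16\,q\sqrt h\,n^{1+1/(4b)}M_0 ,
\]
and $h=O(L)$.
\end{proof}

\subsection{Two Schedules}

\begin{lemma}\label{lem:hadamard}
Over every field there is a $2$-query schedule with $|\Xi|=2^{|\Pi|}$.
\end{lemma}

\begin{proof}
Let $\Xi=\{0,1\}^\Pi$ and $\lambda_{\xi,\rho}=\xi_\rho$. The cube has $|\Xi|/2$ disjoint edges in direction $\pi$, and we let $\mathcal R_\pi$ consist of as many of these as are required. On such an edge, take $\nu_\xi=1$ at the endpoint with $\xi_\pi=1$, and $\nu_\xi=-1$ at the other endpoint.
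\end{proof}

The second schedule makes more queries but is much shorter.

\begin{lemma}\label{lem:sphere}
There is an integer $Q=O(N^{1.2})$ with the following property. If $\F$ contains a nonzero $\gamma$ whose powers $1,\gamma,\dots,\gamma^{Q-1}$ are distinct, then there is a $q$-query schedule with $q\le Q$ and $|\Xi|=2^{O(N)}$.
\end{lemma}

\begin{proof}
Put
\[
\sigma=\lceil N^{1/10}\rceil,\qquad d=\max\{12,\lceil2N/\log\sigma\rceil\},\qquad Q=d\sigma^2 .
\]
Since $N\ge2$, we have $\sigma\ge2$ and $Q=O(N^{1.2})$. The choice of $d$ ensures that $\sigma^{d/2}\ge2^N$ and $\sigma^{d/2}\ge d\sigma^2$. The squared Euclidean norm takes at most $d\sigma^2$ values on $\{0,\dots,\sigma-1\}^d$, so some value $S$ is taken at least $2^N$ times. Choose distinct points $g_\pi$ of squared norm $S$, one for each $\pi\in\Pi$. They are nonzero, and by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:inner}
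\langle g_\pi,g_\pi\rangle=S,\qquad\langle g_\rho,g_\pi\rangle\in\{0,\dots,S-1\}\quad\text{for }\rho\ne\pi .
\end{equation}
Now put
\[
q=S+1\le Q,\qquad\beta=2dq\sigma,\qquad\Xi=\{0,\dots,\beta-1\}^d,\qquad\lambda_{\xi,\rho}=\gamma^{\langle g_\rho,\xi\rangle}.
\]
Then $\log|\Xi|=O(d\log N)=O(N)$, because $\log\sigma\ge(\log N)/10$.

Fix $\pi$. Partition $\Xi$ into maximal arithmetic progressions with difference $g_\pi$. Starting from its first point, cut each progression into runs of $q$ consecutive points. If $\xi$ is left over, then $\xi+(q-1)g_\pi\notin\Xi$, so some coordinate of $\xi$ is at least $\beta-q\sigma$. Such points form a fraction at most $dq\sigma/\beta=1/2$ of $\Xi$. Hence there are at least $|\Xi|/(2q)$ runs, and we choose $\mathcal R_\pi$ among them.

It remains to check \eqref{eq:decode}. Let $p(x)=\sum_{j=0}^Sp_jx^j$ be the polynomial that vanishes at $1,\gamma,\dots,\gamma^{S-1}$ and satisfies $p(\gamma^S)=1$. On a run $\{\xi+jg_\pi:0\le j\le S\}$, give the point $\xi+jg_\pi$ the coefficient $p_j\gamma^{-\langle g_\pi,\xi\rangle}$. The left side of \eqref{eq:decode} becomes
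\[
\gamma^{\langle g_\rho-g_\pi,\xi\rangle}\,p\big(\gamma^{\langle g_\rho,g_\pi\rangle}\big).
\]
By \eqref{eq:inner}, this is $1$ for $\rho=\pi$ and $0$ otherwise.
\end{proof}

\subsection{Proofs of the Main Theorems}

We first collect the two resulting bounds.

\begin{theorem}\label{thm:master}
There is a constant $C_0\ge1$ such that the following hold over every field, for all integers $b\ge2$ and $n>2b$, with $L=b\log n$.
\begin{enumerate}
\item[(a)] If $M\ge n^{C_0b\log b}$, then $T(n,n,M)=O\big(Mn^{1+1/(4b)}L^{2.7}\log^5L\big)$.
\item[(b)] If $M\ge2^{2^{C_0L}}$, then $T(n,n,M)=O\big(Mn^{1+1/(4b)}L^{1.5}\log^5L\big)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:field} with the larger of $P$ and the integer $Q$ from Lemma~\ref{lem:sphere}. Both are $O(L^{1.2})$, so passing to the extension costs a factor $O(\log^2L)$.

For (a), use Lemma~\ref{lem:untwist} with the schedule of Lemma~\ref{lem:sphere}. Then $q=O(L^{1.2})$ and $M_0\le(2b)^N2^{O(N)}=n^{O(b\log b)}$. For (b), use the schedule of Lemma~\ref{lem:hadamard}. Then $q=2$ and $M_0\le(2b)^N2^{2^N}\le2^{2^{O(L)}}$. In both cases, \eqref{eq:block} extends the bound to all $M\ge M_0$.
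\end{proof}

In the next three proofs we assume $n\ge16$, since the schoolbook algorithm handles smaller $n$. Each choice of $b$ below satisfies $n>2b$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $b=\lceil\log n/\log\log n\rceil\ge2$. Then $b\log b=O(\log n)$, $L\le\log^2n$ and $n^{1/(4b)}\le(\log n)^{1/4}$. Theorem~\ref{thm:master}(a) applies to all $M\ge n^{C\log n}$ for a suitable constant $C$. It gives $O(nM(\log n)^{5.65}(\log\log n)^5)=O(nM\log^6n)$ operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Take $C'=2C_0$ and $b=\lfloor\min\{K/(C_0\log K),\ \log n\}\rfloor$. If $b<2$, then $C'(\log K)/K\ge1$ and the schoolbook algorithm suffices. Otherwise we have $C_0b\log b\le K$, $L\le\log^2n$, and
\[
\frac1{4b}\le\frac{C_0\log K}{2K}+\frac1{2\log n}.
\]
The result follows from Theorem~\ref{thm:master}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
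Take $b=\lceil\log n\rceil$ in Theorem~\ref{thm:master}(b). Then $n^{1/(4b)}\le2$ and $L=O(\log^2n)$.
\end{proof}

\section{Applications}\label{sec:apps}

In this section, $C$ is the constant of Theorem~\ref{thm:main}.

\subsection{Lower Bound Methods}

\begin{proof}[Proof of Corollary~\ref{cor:barrier}]
The direct sum of $M$ copies of $A$ has a circuit of size at most $T(n,n,M)$, so $M\mu(A)\le T(n,n,M)$. Take $M$ large and apply Theorem~\ref{thm:limit}.
\end{proof}

\subsection{Mass Production of General Circuits}

In a general circuit, the linear maps are interleaved with the multiplications. We handle this by the divide-and-conquer method used for on-line multiplication~\cite{FS74}.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
List the constant $1$, the inputs, the results of the non-scalar multiplications in order, and the outputs. Pad this list with zeros to obtain $w_1,\dots,w_s$, where $s$ is the least power of two exceeding $n$. Thus $s/2\le n$. There are linear forms
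\[
x_j=\sum_{i<j}\alpha_{ji}w_i,\qquad y_j=\sum_{i<j}\alpha'_{ji}w_i
\]
such that each $w_j$ is a constant, an input, the product $x_jy_j$, or the value $x_j$.

For each of the $M$ instances, keep accumulators for all $x_j$ and $y_j$, initially zero. We process an interval $I$ of indices, assuming that the accumulators with $j\in I$ already contain the terms with $i<\min I$. If $I=\{j\}$, we compute $w_j$ in every instance. Otherwise we process the first half of $I$, add its contribution to the accumulators of the second half, and then process the second half.

The middle step applies two fixed square matrices of order $|I|/2\le n$ to $M$ vectors each. By Theorem~\ref{thm:main}, it costs $O(|I|\,M\log^6n)$. There are $O(\log n)$ levels of recursion, and the intervals on each level have total length $s\le2n$.
\end{proof}

\subsection{Kronecker Products and Recursive Algorithms}

The usual algorithm for a Kronecker product of order $H$ takes $O(H\log H)$ operations when the factors have constant order. The same bound now holds, up to a polylogarithmic factor, for arbitrary factors of order up to $2^{c\sqrt{\log H}}$, where $c>0$ is an absolute constant.

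\begin{corollary}
Let $A_1,\dots,A_k$ be square matrices of orders between $2$ and $n$, and suppose that $A_1\otimes\dots\otimes A_k$ has order $H\ge n^{1+C\log n}$. Then $\size(A_1\otimes\dots\otimes A_k)=O(H\log H\log^5n)$.
\end{corollary}

\begin{proof}
Apply the factors one at a time. A factor of order $e$ is applied to $H/e\ge n^{C\log n}$ vectors, at cost $O(H\log^6e)\le O(H\log e\log^5n)$. The numbers $\log e$ sum to $\log H$.
\end{proof}

Finally, we return to the setting of Alman and Yu. Their reduction from recursion to rectangular products \cite[Lemma~6.1]{AY25} combines with Theorem~\ref{thm:main} for any bilinear map.

\begin{corollary}
Suppose that a bilinear map has rank at most $t$, where $t\ge2$, and that its two inputs and its output have dimension at most $2t/3$. For $k\ge2+2C\log t$, its $k$th Kronecker power can be computed with $O(t^k\log^6t)$ operations.
\end{corollary}

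\begin{proof}
The algorithm applies the $k$th Kronecker powers of two encoding matrices, performs $t^k$ multiplications, and applies the $k$th Kronecker power of a decoding matrix. Each of the three powers is applied in $k$ steps. With the steps numbered suitably, step $i$ applies a matrix with at most $t$ rows and columns to at most $(2t/3)^{k-i}t^{i-1}$ vectors. After padding the matrix and the list of vectors, Theorem~\ref{thm:main} bounds the cost of this step by
\[
O\Big(\big((2/3)^{k-i}t^k+t^{1+C\log t}\big)\log^6t\Big).
\]
Summing over $i$ gives the claim, since $t^{1+C\log t}\le t^{k/2}$ and $k\le2t^{k/2}$.
\end{proof}

For matrix multiplication, \cite{AY25} also covers smaller recursion depths $k$, which this corollary does not.

\begin{thebibliography}{IKOS04}

\bibitem[ALP26]{ALP26} J.~Alman, B.~Li and K.~Pratt. The edge of the asymptotic spectrum of tensors. arXiv:2604.01386, 2026.

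\bibitem[AY25]{AY25} J.~Alman and H.~Yu. Improving the leading constant of matrix multiplication. In \emph{SODA}, 2025. arXiv:2410.20538.

\bibitem[ABZ26]{ABZ26} A.~Amanov, M.~van den Berg and J.~Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

\bibitem[Beh46]{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem[BCS97]{BCS97} P.~B\"urgisser, M.~Clausen and M.~A. Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem[Cop82]{Cop82} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 11(3):467--471, 1982.

\bibitem[DGY11]{DGY11} Z.~Dvir, P.~Gopalan and S.~Yekhanin. Matching vector codes. \emph{SIAM J. Comput.}, 40(4):1154--1178, 2011.

\bibitem[FS74]{FS74} M.~J. Fischer and L.~J. Stockmeyer. Fast on-line integer multiplication. \emph{J. Comput. System Sci.}, 9(3):317--331, 1974.

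\bibitem[GG13]{GG13} J.~von zur Gathen and J.~Gerhard. \emph{Modern Computer Algebra}, third edition. Cambridge University Press, 2013.

\bibitem[HP98]{HP98} X.~Huang and V.~Y. Pan. Fast rectangular matrix multiplication and applications. \emph{J. Complexity}, 14(2):257--299, 1998.

\bibitem[IKOS04]{IKOS04} Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky and A.~Sahai. Batch codes and their applications. In \emph{STOC}, 2004.

\bibitem[Li26]{Li26} B.~Li. Semidirect sums of tensors and the matrix multiplication exponent. arXiv:2611.04175, 2026.

\bibitem[LR83]{LR83} G.~Lotti and F.~Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 23:171--185, 1983.

\bibitem[OAI26]{OAI26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, \texttt{github.com/openai/math}, October 2026.

\bibitem[Str69]{Str69} V.~Strassen. Gaussian elimination is not optimal. \emph{Numer. Math.}, 13:354--356, 1969.

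\bibitem[Uhl74]{Uhl74} D.~Uhlig. On the synthesis of self-correcting schemes from functional elements with a small number of reliable elements. \emph{Math. Notes}, 15:558--562, 1974.

\bibitem[Uzn26]{Uzn26} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\bibitem[Wil14]{Wil14} R.~Williams. Faster all-pairs shortest paths via circuit complexity. In \emph{STOC}, 2014.

\end{thebibliography}

\end{document}
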